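\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dbar}{\overline{\partial}}

\title{The partial $C^0$-estimate via the heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Sz\'ekelyhidi's partial $C^0$-estimate along
Aubin's continuity method. It rests on a comparison of the heat kernel
of the line bundle with the scalar heat kernel. No Gromov-Hausdorff
limits, holomorphic charts or Ricci flow are used.
\end{abstract}

\maketitle

\section{Introduction}
The partial $C^0$-estimate is a uniform lower bound for the Bergman
kernels of a family of K\"ahler metrics. It was introduced by
Tian~\cite{Tian90, TianICM} in his study of K\"ahler-Einstein metrics
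on Fano manifolds, where it serves to turn a degenerating sequence of
metrics into an algebraic degeneration. In this paper we derive the
estimate along Aubin's continuity method~\cite{Aub84} from a direct
computation with the heat equation.

We begin with the definitions. A polarized manifold $(M,\omega,L)$ is a
compact connected K\"ahler manifold of complex dimension $n$, together
with a Hermitian holomorphic line bundle $L$ of curvature
$-\sqrt{-1}\omega$. Its Bergman kernels are the functions
\[ \rho_{\omega,k}(x) = \sum_i |s_i(x)|^2, \]
where $\{s_i\}$ is a basis of $H^0(L^k)$, orthonormal for the volume
form $(k\omega)^n/n!$. Equivalently, $\rho_{\omega,k}(x)$ is the largest
value of $|s(x)|^2$ among holomorphic sections of unit $L^2$-norm.

Let $M$ be Fano, let $L=K_M^{-1}$, and let $\alpha\in 2\pi c_1(M)$ be a
K\"ahler form. The continuity method consists of the metrics
$\omega_t\in 2\pi c_1(M)$ satisfying
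\begin{equation}\label{eq:Aubin}
  \Ric(\omega_t) = t\omega_t + (1-t)\alpha.
\end{equation}
(Absorbing the factor $2\pi$ into the curvature forms only multiplies
the Bergman kernels by a constant.) Our goal is the following theorem of
Sz\'ekelyhidi~\cite{Sz16}.

\begin{theorem}\label{thm:main}
Suppose that $\omega_t$ solves \eqref{eq:Aubin} for $t\in[0,T)$, where
$T\leqslant 1$. Then $\rho_{\omega_t,k_0} > c$ on $M$ for all
$t\in[0,T)$, with an integer $k_0$ and a constant $c>0$ that depend only
on $M$ and $\alpha$.
\end{theorem}

The equation is only needed to bound the Ricci curvature from below and
the diameter from above. What we actually prove is the following.

\begin{theorem}\label{thm:general}
Given $n$ and $d$, there are computable constants $k_0\in\mathbf{N}$ and
$c>0$ such that $\rho_{\omega,k_0}>c$ on every $n$-dimensional polarized
manifold with $\Ric(\omega)\geqslant 0$ and diameter at most $d$.
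\end{theorem}

By Myers' theorem this includes Tian's conjecture~\cite{TianICM} for all
Fano manifolds with $\Ric(\omega)\geqslant t_0\omega$, $t_0>0$. Apart
from the computability of the constants (which are very large),
Theorem~\ref{thm:general} is known, and our contribution is the proof.

The earlier proofs build on the structure theory of limit spaces.
Donaldson-Sun~\cite{DS14} treated two-sided Ricci bounds, by
transplanting a Gaussian section from the regular part of a tangent cone
in the sense of Cheeger-Colding~\cite{CC97}. The proof of
Theorem~\ref{thm:main} in \cite{Sz16} adapts the extension of this
method to conical metrics by Chen-Donaldson-Sun~\cite{CDS15}. Tian's
conjecture was then obtained from the compactness theory for the
K\"ahler-Ricci flow of Chen-Wang~\cite{CW20} and Bamler~\cite{Bam18},
see also Tian-Zhang~\cite{TZ16} and Jiang~\cite{Jiang16}. The closest
result to Theorem~\ref{thm:general} is due to
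Liu-Sz\'ekelyhidi~\cite{LS22}, with refinements by Zhang~\cite{Zhang19}.
It is more general, since it allows a negative lower bound for the Ricci
curvature. Its proof uses Perelman's pseudolocality theorem to find
holomorphic charts on almost Euclidean balls, and estimates on the size
of the singular set to cut off the model section. The argument below
needs neither charts nor cutoff functions, and no limit space is formed.

We now describe the idea. Our candidate for a peak section at $p$ is the
heat kernel $\sigma_t$ of the connection Laplacian on $L$, with pole at
$p$. On $\mathbf{C}^n$, with $p=0$, Mehler's formula gives
\[ \sigma_t = (4\pi\sinh t)^{-n}\exp\Big(-\frac{|z|^2}{4}\coth t\Big) \]
in a unitary frame that is parallel along rays. If $H$ is the scalar
heat kernel, this implies the first order equation
\begin{equation}\label{eq:Mehler}
  \sinh t\,\big(e^{-t}\nabla^{1,0}\sigma + e^{t}\,\dbar\sigma\big)
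  = t\, d\log H\otimes\sigma,
\end{equation}
which makes sense on any polarized manifold. Since $d\log H$ is real,
\eqref{eq:Mehler} forces $|\dbar\sigma| = e^{-2t}|\nabla^{1,0}\sigma|$,
and so $\sigma_t$ is nearly holomorphic for large $t$. Our main
observation is that when $\Ric\geqslant0$, the $L^1$-norm of the error
in \eqref{eq:Mehler} is controlled by the derivative of the entropy of
$H$. The entropy is monotone and bounded, so the error is small at some
controlled scale. It remains to rule out that $\sigma_t$ itself is
negligible, which can happen because of holonomy. For this we pass to a
bounded power of $L$, which we find by applying the Cheeger-Yau heat
kernel comparison to the unit circle bundle.

Several ingredients have a history. The heat equation and Mehler's
formula were applied to high powers of a line bundle, for a fixed
metric, by Bismut~\cite{Bis87} and Bouche~\cite{Bou90}, and the circle
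bundle was used by Zelditch~\cite{Zel98}. The entropy identities we need
are those of Ni~\cite{Ni04}, modelled on Perelman's. Selecting a scale
by means of a monotone quantity is the principle behind
Cheeger-Naber~\cite{CN13}. Entropy is used to measure closeness to a
cone in Cheeger-Jiang-Naber~\cite{CJN21}, and recently in the K\"ahler
setting by Jiang-Liu~\cite{JL26}; see also Ge~\cite{Ge26} for a recent
use of the Fisher information of the heat kernel. The idea of removing
holonomy by taking a power of $L$ is from \cite{DS14}, where it is done
by Diophantine approximation on the tangent cone. Our version is
analogous to Anderson's bound~\cite{An90} on the order of the
fundamental group in terms of volume growth.

Section~\ref{sec:background} lists the classical facts that we use. In
Section~\ref{sec:entropy} we find a good scale, in
Section~\ref{sec:Mehler} we estimate the error in \eqref{eq:Mehler}, and
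in Section~\ref{sec:circle} we deal with the holonomy. The theorems are
proved in Section~\ref{sec:proof}.

\section{Background}\label{sec:background}
Let $(M,\omega,L)$ be polarized, with Riemannian metric $g$, so that
$\omega=g(J\cdot,\cdot)$. Integrals are taken with respect to
$\omega^n/n!$, and $\Vert\cdot\Vert$ is the $L^2$-norm. On any bundle we
write $\Delta=-\nabla^*\nabla$. From now on $t$ is the time variable of
the heat equation $\partial_t=\Delta$, and $H_t(x,y)$ is the heat kernel
on functions.

We need two standard heat kernel estimates on closed Riemannian
manifolds. Li-Yau~\cite{LY86} showed that if $\Ric\geqslant0$, then
\[ H_t(x,y)\leqslant C\,\Vol(B(x,\sqrt t))^{-1/2}\,
   \Vol(B(y,\sqrt t))^{-1/2}, \]
with $C$ depending only on the dimension. Cheeger-Yau~\cite{CY81} showed
that if the dimension is $N$ and $\Ric\geqslant -(N-1)\kappa g$ with
$\kappa\geqslant0$, then $H_t(x,y)$ is at least the heat kernel of the
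simply connected $N$-dimensional space of curvature $-\kappa$, at time
$t$ and distance $d(x,y)$.

\begin{defn}
Let $A\geqslant1$. A polarized manifold is $A$-admissible if
$\Ric\geqslant0$ and
\begin{equation}\label{eq:upper}
  H_t(x,y)\leqslant A\min(t,1)^{-n}
  \quad\text{for all } x,y\in M \text{ and } t>0.
\end{equation}
\end{defn}

The manifolds in Theorem~\ref{thm:general} are $A$-admissible for some
$A=A(n,d)$. Indeed, we can assume $d\geqslant1$, and
$\Vol(M)\geqslant(2\pi)^n/n!$ since $c_1(L)^n$ is a positive integer.
By Bishop-Gromov $\Vol(B(x,r))\geqslant (r/d)^{2n}\Vol(M)$ for
$r\leqslant1$, and the Li-Yau estimate gives \eqref{eq:upper}. Note also
that if $(M,\omega,L)$ is $A$-admissible, then so is $(M,k\omega,L^k)$
for every integer $k\geqslant1$, because its scalar heat kernel is
$k^{-n}H_{t/k}$.

Next we recall Kato's inequality (see \cite{HSU77}). Suppose that a
smooth time dependent section $\beta$ of a Hermitian bundle with a
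metric connection satisfies $(\partial_t-\Delta+R)\beta=\gamma$, where
$R$ is a non-negative Hermitian endomorphism. Then
$(\partial_t-\Delta)\sqrt{|\beta|^2+\epsilon}\leqslant|\gamma|$ for all
$\epsilon>0$. Integrating, and respectively using the maximum principle,
we get for $\tau<t$
\begin{align}
  \Vert\beta_t\Vert_{L^1} &\leqslant \Vert\beta_\tau\Vert_{L^1}
   +\int_\tau^t\Vert\gamma_r\Vert_{L^1}\,dr, \label{eq:Kato1}\\
  |\beta_t(x)| &\leqslant \int_M H_{t-\tau}(x,\cdot)\,|\beta_\tau|
   \qquad\text{if }\gamma=0. \label{eq:Kato2}
\end{align}
By \eqref{eq:Kato2}, the heat kernel of $\Delta$ on any power of $L$ is
bounded in norm by $H_t$.

Fix $p\in M$. For $m\in\mathbf{Z}$ let $Q_m(t)$ be the value at $(p,p)$
of the heat kernel on $L^m$. In terms of an orthonormal basis of
eigensections, $-\Delta\phi_i=\lambda_i\phi_i$, we have
\begin{equation}\label{eq:Q}
  Q_m(t)=\sum_i e^{-\lambda_it}|\phi_i(p)|^2\leqslant H_t(p,p).
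\end{equation}
In particular $Q_m$ is non-increasing and $\log Q_m$ is convex. Complex
conjugation shows that $Q_{-m}=Q_m$.

Finally, we use two consequences of the Bochner-Kodaira formula (see
\cite[Chapters VII, VIII]{Dem}). On sections of $L$ we have
$-\Delta=2\dbar^*\dbar+n$, or equivalently
\begin{equation}\label{eq:BK}
  \Vert\nabla^{1,0}s\Vert^2=\Vert\dbar s\Vert^2+n\Vert s\Vert^2.
\end{equation}
If $\Ric\geqslant0$, and $\Pi$ is the orthogonal projection onto
$H^0(L)$, then H\"ormander's estimate says that
\begin{equation}\label{eq:Hormander}
  \Vert s-\Pi s\Vert^2\leqslant\Vert\dbar s\Vert^2.
\end{equation}
The holomorphic sections form the eigenspace $\lambda=n$, so on an
$A$-admissible manifold \eqref{eq:Q} gives
\begin{equation}\label{eq:rhoupper}
  \rho_{\omega,1}(p)\leqslant e^nQ_1(1)\leqslant e^nA.
\end{equation}

In the next three sections $(M,\omega,L)$ is $A$-admissible, and
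$p\in M$ is fixed.

\section{The choice of scale}\label{sec:entropy}
Write $H=H_t(p,\cdot)$ and $f=\log H$, and define
\[ I(t)=\int_M|\nabla f|^2H,\qquad D(t)=n-tI(t),\qquad
   E=\nabla^2f+\frac{g}{2t}. \]
Both $D$ and $E$ vanish on $\mathbf{C}^n$. The following is a form of
Ni's entropy monotonicity~\cite{Ni04}, and we include the proof.

\begin{prop}\label{prop:entropy}
The function $tD(t)$ is non-negative and non-decreasing, and
\begin{equation}\label{eq:ED}
  \int_0^t2\tau^2\int_M|E|^2H\,d\tau\leqslant tD(t).
\end{equation}
In addition
\begin{equation}\label{eq:sum}
  \sum_{k=2}^\infty\frac{D(n/k)}{k}\leqslant\log\big((4\pi en)^nA\big).
\end{equation}
\end{prop}
\begin{proof}
Integration by parts gives $I=-\int(\Delta f)H$, and the Bochner formula
gives
\[ (\partial_t-\Delta)\big(|\nabla f|^2H\big)
   =-2\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)H. \]
Since $\int H=1$ and the real dimension is $2n$, it follows that
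\[ I'\leqslant-2\int_M|\nabla^2f|^2H
   \leqslant-\frac1n\int_M(\Delta f)^2H\leqslant-\frac{I^2}{n}. \]
Hence $I\leqslant n/t$, that is $0\leqslant D\leqslant n$. Expanding
$|E|^2=|\nabla^2f|^2+t^{-1}\Delta f+n/(2t^2)$, we find
\[ 2t^2\int_M|E|^2H\leqslant-t^2I'-2tI+n=(tD)'. \]
This proves the monotonicity, and \eqref{eq:ED} follows since $tD\to0$
as $t\to0$.

Consider now the entropy $N(t)=-\int fH-n\log t$, which satisfies
$N'=I-n/t=-D/t$. Let $r=d(p,\cdot)$. The Cheeger-Yau estimate gives
$-f\leqslant n\log(4\pi t)+r^2/4t$, and the Laplacian comparison
$\Delta r^2\leqslant4n$ gives $\int r^2H\leqslant4nt$. Therefore
$N(t)\leqslant n\log(4\pi e)$ for all $t$. On the other hand
$N(n)\geqslant-\log A-n\log n$ by \eqref{eq:upper}, and so
\[ \int_0^n\frac{D(t)}{t}\,dt\leqslant\log\big((4\pi en)^nA\big). \]
As $tD(t)$ is non-decreasing, the interval $[n/k,n/(k-1)]$ contributes
at least
\[ \frac nk D(n/k)\int_{n/k}^{n/(k-1)}\frac{dt}{t^2}=\frac{D(n/k)}{k} \]
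to this integral. Summing over $k$ gives \eqref{eq:sum}.
\end{proof}

\section{An approximate Mehler formula}\label{sec:Mehler}
Choose a unit vector $v\in L_p$, and let
\[ \sigma=\sigma_t=\sum_ie^{-\lambda_it}\langle v,\phi_i(p)\rangle\phi_i \]
be the solution of the heat equation on $L$ with initial value
$v\delta_p$. Here the $\phi_i$ are the eigensections of $L$. We have
\begin{equation}\label{eq:sigma}
  |\sigma|\leqslant H,\qquad \Vert\sigma_t\Vert^2=Q_1(2t),\qquad
  \Vert\Pi\sigma_t\Vert^2=e^{-2nt}\rho_{\omega,1}(p).
\end{equation}
For an $L$-valued 1-form $\beta$, let $\beta^+$ and $\beta^-$ denote its
$(1,0)$ and $(0,1)$ parts. Set
\[ X=\nabla\sigma,\qquad Y=df\otimes\sigma,\qquad
   a_\pm(t)=e^{\mp t}\sinh t. \]
Then $X^-=\dbar\sigma$, and the error in \eqref{eq:Mehler} is
\[ Z=a_+X^++a_-X^--tY. \]
The following estimate is the heart of the proof.

\begin{prop}\label{prop:Mehler}
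For all $t>0$ we have $\Vert Z_t\Vert_{L^1}\leqslant\sqrt{tD(t)}$.
\end{prop}
\begin{proof}
We will compute $\Box Z$, where $\Box=\partial_t-\Delta+\Ric$ acts on
$L$-valued 1-forms. This operator preserves types, since the metric is
K\"ahler. We work in a real orthonormal frame, and sum over repeated
indices.

The curvature $F=-\sqrt{-1}\omega$ of $L$ is parallel, so commuting
derivatives gives
\[ \Delta X_j=\nabla_i(\nabla_jX_i+F_{ij}\sigma)
   =\nabla_j\Delta\sigma+\Ric_{ij}X_i+2F_{ij}X_i. \]
Thus $\Box X=-2\sqrt{-1}\,X\circ J$, or in other words
\begin{equation}\label{eq:boxX}
  \Box X^\pm=\pm2X^\pm.
\end{equation}
The coefficients $a_\pm$ solve $a_\pm'\pm2a_\pm=1$, and therefore
\begin{equation}\label{eq:boxaX}
  \Box(a_+X^++a_-X^-)=X.
\end{equation}

To deal with $Y$, write $\sigma=Hu$. Then $|u|\leqslant1$, and
\[ Y=dH\otimes u,\qquad X-Y=H\nabla u,\qquad
   (\partial_t-\Delta)u=2f_i\nabla_iu. \]
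The 1-form $dH$ satisfies $(\partial_t-\Delta+\Ric)dH=0$, and
$H_{ij}=H(f_{ij}+f_if_j)$. It follows that
\[ \begin{aligned}
  \Box Y_j&=H_j\,(\partial_t-\Delta)u-2H_{ij}\nabla_iu
   =-2Hf_{ij}\nabla_iu\\
  &=\frac1t(X_j-Y_j)-2HE_{ij}\nabla_iu.
\end{aligned} \]
So $\Box(tY_j)=X_j-2tHE_{ij}\nabla_iu$. Subtracting this from
\eqref{eq:boxaX} we arrive at
\begin{equation}\label{eq:boxZ}
  \Box Z_j=2tHE_{ij}\nabla_iu.
\end{equation}

Next let $U(t)=\int|\nabla u|^2H$. The equation for $u$ implies
$(\partial_t-\Delta)(|u|^2H)=-2|\nabla u|^2H$, while
$0\leqslant\int|u|^2H\leqslant1$. Hence
\begin{equation}\label{eq:U}
  \int_0^\infty2U(\tau)\,d\tau\leqslant1.
\end{equation}
In particular there are times $\tau_i\to0$ with
$U(\tau_i)\leqslant1/\tau_i$. For $\tau\leqslant1$ we have
$a_\pm(\tau)\leqslant4\tau$, so
$|Z_\tau|\leqslant5\tau(|\nabla f|+|\nabla u|)H$. Using
$I(\tau)\leqslant n/\tau$, this shows that
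\[ \Vert Z_{\tau_i}\Vert_{L^1}
   \leqslant5\tau_i\big(\sqrt{I(\tau_i)}+\sqrt{U(\tau_i)}\big)\to0. \]
Since $\Ric\geqslant0$, we can apply \eqref{eq:Kato1} to
\eqref{eq:boxZ} on $[\tau_i,t]$. Letting $i\to\infty$, we get
\[ \begin{aligned}
  \Vert Z_t\Vert_{L^1}
  &\leqslant\int_0^t2\tau\int_M|E|\,|\nabla u|\,H\,d\tau\\
  &\leqslant\Big(\int_0^t2\tau^2\int_M|E|^2H\,d\tau\Big)^{1/2}
   \Big(\int_0^t2U\,d\tau\Big)^{1/2}.
\end{aligned} \]
The result follows from \eqref{eq:ED} and \eqref{eq:U}.
\end{proof}

Taking $t=n$ we can now bound the Bergman kernel from below by the heat
kernel.

\begin{prop}\label{prop:Bergman}
We have $\rho_{\omega,1}(p)\geqslant\frac12Q_1(2n)-3A\sqrt{D(n)}$.
\end{prop}
\begin{proof}
All sections are evaluated at time $n$ unless indicated otherwise. Since
$f$ is real, we have $|Y^+|=|Y^-|$, and so the two components of $Z$
give
\[ a_-|X^-|\leqslant a_+|X^+|+|Z^+|+|Z^-|. \]
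Here $a_+/a_-=e^{-2n}$ and $a_->3$, so
$|X^-|\leqslant e^{-2n}|X^+|+\frac12|Z|$. We multiply by $2|X^-|$, use
$2e^{-2n}|X^+||X^-|\leqslant e^{-4n}|X^+|^2+|X^-|^2$, and integrate to
obtain
\[ \Vert X^-\Vert^2\leqslant e^{-4n}\Vert X^+\Vert^2
   +\Vert Z\Vert_{L^1}\sup|X^-|. \]
By \eqref{eq:BK}, $\Vert X^+\Vert^2=\Vert X^-\Vert^2+n\Vert\sigma\Vert^2$.
As $ne^{-4n}\leqslant\frac14$, it follows that
\begin{equation}\label{eq:dbar}
  \Vert\dbar\sigma\Vert^2\leqslant\frac12\Vert\sigma\Vert^2
  +2\Vert Z\Vert_{L^1}\sup|X^-|.
\end{equation}

To bound the supremum, note that by \eqref{eq:boxX} we can apply
\eqref{eq:Kato2} to $X^-$, with $R=\Ric+2$. Together with the
Cauchy-Schwarz inequality this gives
\[ |X^-(x)|^2\leqslant H_n(x,x)\,\Vert\nabla\sigma_{n/2}\Vert^2
   \leqslant A\sum_i\lambda_ie^{-n\lambda_i}|\phi_i(p)|^2. \]
We have $\lambda e^{-n\lambda/2}\leqslant1/n$ for all $\lambda\geqslant0$,
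and $Q_1(n/2)\leqslant2A$ by \eqref{eq:upper} and \eqref{eq:Q}. Thus
$\sup|X^-|\leqslant A\sqrt{2/n}$, and by Proposition~\ref{prop:Mehler}
the last term in \eqref{eq:dbar} is at most $3A\sqrt{D(n)}$. Finally
\eqref{eq:sigma} and \eqref{eq:Hormander} imply
\[ \rho_{\omega,1}(p)\geqslant\Vert\Pi\sigma\Vert^2
   \geqslant\Vert\sigma\Vert^2-\Vert\dbar\sigma\Vert^2
   \geqslant\frac12Q_1(2n)-3A\sqrt{D(n)}. \qedhere \]
\end{proof}

\section{The circle bundle}\label{sec:circle}
To make use of Proposition~\ref{prop:Bergman} we need a lower bound for
the heat kernel of $L$ on the diagonal. The orbifold $\mathbf{C}^n/\Gamma$,
with $\Gamma$ acting non-trivially on the fiber over the origin, shows
that we should only expect this for a suitable power of $L$.

\begin{prop}\label{prop:circle}
There are $m_0\in\mathbf{N}$ and $b\in(0,1]$, depending only on $n$ and
$A$, such that $Q_m(2n)\geqslant b$ for some $m$ with
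$1\leqslant m\leqslant m_0$.
\end{prop}
\begin{proof}
Let $\pi:P\to M$ be the unit circle bundle of $L$. Let $\theta$ be the
real connection form, with integral $2\pi$ over each fiber, so that
$d\theta=\pm\pi^*\omega$. For $\Lambda\geqslant1$, to be chosen below,
we equip $P$ with the metric
\[ \widehat g=\Lambda\,\pi^*g+\Lambda^2\theta^2. \]
The fibers are geodesics, and the differential of the unit vertical form
$\Lambda\theta$ is, up to sign, the K\"ahler form of the base metric
$\Lambda g$. The formulas for the Ricci curvature of a circle bundle
(see \cite[Chapter 9]{Besse}) then read
\[ \widehat{\Ric}(\xi,\xi)=\frac n2,\qquad
   \widehat{\Ric}(\xi,w)=0,\qquad
   \widehat{\Ric}(w,w)=\Ric(\pi_*w,\pi_*w)-\frac12, \]
for a vertical unit vector $\xi$ and a horizontal unit vector $w$. The
mixed term vanishes because $\omega$ is parallel. Thus
$\widehat{\Ric}\geqslant-\frac12\widehat g$ for every $\Lambda$. By the
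Cheeger-Yau estimate, the heat kernel of $P$ satisfies
$\widehat H_1(q,q)\geqslant c_n$ for all $q$, where $c_n>0$ depends only
on $n$.

Decomposing functions on $P$ into Fourier modes along the fibers
identifies $L^2(P)$ with the sum of the spaces $L^2(M,L^m)$,
$m\in\mathbf{Z}$, with the squared norms multiplied by
$2\pi\Lambda^{n+1}$. On the $m$-th summand the Laplacian of $P$ acts as
$\Lambda^{-1}\Delta-m^2/\Lambda^2$. For $q\in\pi^{-1}(p)$ we therefore
have
\[ \sum_{m\in\mathbf{Z}}e^{-m^2/\Lambda^2}Q_m(1/\Lambda)
   =2\pi\Lambda^{n+1}\widehat H_1(q,q)\geqslant2\pi c_n\Lambda^{n+1}. \]

Choose $\Lambda=\max(1,A/c_n)$, so that the right hand side is at least
$6A\Lambda^n$. Then choose $m_0\geqslant1$ such that
$\sum_{m>m_0}e^{-m^2/\Lambda^2}\leqslant1$. By \eqref{eq:upper} and
\eqref{eq:Q} we have $Q_m(1/\Lambda)\leqslant A\Lambda^n$ for all $m$,
so the terms with $m=0$ or $|m|>m_0$ add up to at most $3A\Lambda^n$.
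Since $Q_{-m}=Q_m$, there must be an $m$ with
$1\leqslant m\leqslant m_0$ and
\[ Q_m(1/\Lambda)\geqslant\frac{A\Lambda^n}{m_0}\geqslant\frac1{m_0}. \]

It remains to pass from time $1/\Lambda$ to time $2n$. Using
\eqref{eq:upper} again,
\[ Q_m\big(1/(2\Lambda)\big)\leqslant2^nA\Lambda^n
   \leqslant2^nm_0\,Q_m(1/\Lambda). \]
Since $\log Q_m$ is convex, its derivative is then at least
$-2\Lambda\log(2^nm_0)$ for all $t\geqslant1/\Lambda$. We can therefore
take $b=m_0^{-1}(2^nm_0)^{-4n\Lambda}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:general}}
\label{sec:proof}
We will apply the preceding results to the rescaled manifolds
$(M,k\omega,L^k)$, which are admissible with the same constant $A$.
Under this rescaling the quantities $D(t)$, $Q_m(t)$ and
$\rho_{\omega,1}$ are replaced by
\[ D(t/k),\qquad k^{-n}Q_{km}(t/k),\qquad\rho_{\omega,k}. \]

\begin{proof}[Proof of Theorem~\ref{thm:general}]
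Let $A=A(n,d)$ be as in Section~\ref{sec:background}, and let $m_0,b$ be
given by Proposition~\ref{prop:circle}. Define $c_1$ and $\epsilon$, and
then choose an integer $k_1$, so that
\[ c_1=\frac{b}{4m_0^n},\qquad 3A\sqrt{m_0\epsilon}=c_1,\qquad
   \epsilon\sum_{k=2}^{k_1}\frac1k>\log\big((4\pi en)^nA\big). \]
All of these depend only on $n$ and $d$.

Let $p\in M$. By \eqref{eq:sum} there is a $k\leqslant k_1$ with
$D(n/k)\leqslant\epsilon$. Proposition~\ref{prop:circle}, applied to
$(M,k\omega,L^k)$, gives an $m\leqslant m_0$ with
$k^{-n}Q_{km}(2n/k)\geqslant b$. Set $j=km$. Since $Q_j$ is
non-increasing and $tD(t)$ is non-decreasing, we have
\[ j^{-n}Q_j(2n/j)\geqslant m^{-n}b\geqslant4c_1,\qquad
   D(n/j)\leqslant mD(n/k)\leqslant m_0\epsilon. \]
Proposition~\ref{prop:Bergman}, applied to $(M,j\omega,L^j)$, now shows
that
\[ \rho_{\omega,j}(p)\geqslant2c_1-3A\sqrt{m_0\epsilon}=c_1. \]

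The exponent $j\leqslant k_1m_0$ may depend on $p$, and we remove this
dependence by taking powers, as in \cite{DS14}. Let $k_0=(k_1m_0)!$ and
$l=k_0/j$. Choose $s\in H^0(L^j)$ of unit norm with
$|s(p)|^2\geqslant c_1$. By \eqref{eq:rhoupper}, applied to
$(M,j\omega,L^j)$ at every point, we have $\sup|s|^2\leqslant e^nA$. The
section $s^l\in H^0(L^{k_0})$ then has squared norm at most
$l^n(e^nA)^{l-1}$ with respect to $(k_0\omega)^n/n!$. Since
$c_1<1<e^nA$, we conclude that
\[ \rho_{\omega,k_0}(p)\geqslant\frac{c_1^l}{l^n(e^nA)^{l-1}}
   >k_0^{-n}\Big(\frac{c_1}{e^nA}\Big)^{k_0}, \]
and we take the last expression as $c$. Every constant has been obtained
explicitly from $n$, $d$ and the dimensional constants in the Li-Yau and
Cheeger-Yau estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t$ denote the parameter in \eqref{eq:Aubin} once more. We have
$\Ric(\omega_t)\geqslant t\omega_t\geqslant0$, so by
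Theorem~\ref{thm:general}, with $L=K_M^{-1}$, it is enough to bound the
diameter of $\omega_t$ in terms of $M$ and $\alpha$.

By Yau's theorem~\cite{Yau78} and the implicit function theorem (see
\cite{Aub84}), Equation~\eqref{eq:Aubin} has a smooth family of
solutions for $t\in[0,t_0]$, where $t_0\in(0,1)$ depends only on $M$ and
$\alpha$. For each $t\in[0,1)$ the equation has at most one solution, by
Bando-Mabuchi~\cite{BM87} (see also \cite{Ber15}). So for
$t\leqslant t_0$ the $\omega_t$ belong to this fixed compact family, and
their diameters are bounded. For $t\geqslant t_0$ Myers' theorem bounds
the diameter by $\pi\sqrt{(2n-1)/t_0}$.
\end{proof}

\end{document}
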